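\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem*{introA}{Theorem \ref{TheoremFourThirds}}
\newtheorem*{introB}{Theorem \ref{TheoremAllDimensions}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Commutators and the tangent space to the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

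\begin{abstract}
We give a short proof of the theorem of Ramkumar and Sammartano that the first
Brian\c{c}on-Iarrobino conjecture holds for $\Hilb^d\PP^3$ up to a factor of $\frac43$.
The proof is linear algebra and applies directly to an arbitrary ideal: it bounds the
tangent space in terms of the centralizer of two commuting matrices.
The same bound yields a brief proof of the sharp inequality of Mackenzie and Rezaee.
Furthermore, we use it to prove the conjecture in every dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The Hilbert scheme $\Hilb^d\PP^n$ parametrizes subschemes of $\PP^n$ of dimension zero and
length $d$. Fogarty \cite{Fogarty} showed that it is smooth when $n=2$. For $n\geq3$ it is
singular in general, and it is natural to ask how large its tangent spaces can be.
Every finite subscheme lies in an affine chart, so the question concerns ideals $I$ of
colength $d$ in $S=\kk[x_1,\ldots,x_n]$. We write $T(I)$ for the tangent space at the point
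$[I]$, and $\mm=(x_1,\ldots,x_n)$. In 1978, Brian\c{c}on and Iarrobino proposed an answer
for the lengths at which a fat point is available.

\begin{conj}[\cite{BI}]\label{ConjectureBI}
If $d=\binom{r+n-1}{n}$, then $\dim_\kk T(I)\leq\dim_\kk T(\mm^r)$ for every
$[I]\in\Hilb^d\Aff^n$.
\end{conj}

Ramkumar and Sammartano \cite[Theorem 4.2]{RS} established the case $n=3$ up to a factor of
$\frac43$, and deduced that $\dim\Hilb^d\PP^3\leq3.64\cdot d^{4/3}$ for $d\gg0$.
Our main purpose is to give a simpler proof of their theorem.

\begin{introA}
If $d\leq\binom{r+2}{3}$, then every $[I]\in\Hilb^d\PP^3$ satisfies
$$\dim_\kk T(I)\leq(2r+1)d\leq\frac43\dim_\kk T(\mm^r).$$
\end{introA}

The argument in \cite{RS} reduces to characteristic $0$ and to a Borel-fixed ideal, slices
this ideal into ideals $I_i\subseteq\kk[y,z]$, and computes the length of each
$\Hom(I_i,\kk[y,z]/I_j)$ by means of Ext and canonical modules. The sum of these lengths is at
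most $(2p+1)d$, where $x^p$ is the least power of $x$ in the ideal.
Mackenzie and Rezaee \cite{MR} replaced the homological step with bijections between lattice
regions. By finding two correction terms, they removed the factor $\frac43$ and settled
Conjecture \ref{ConjectureBI} for $n=3$. Rezaee and Saberi \cite{RezaeeSaberi} gave another
proof, with a finer count of lattice regions that also treats further values of $d$.
All three proofs go through Borel-fixed ideals and compare their slices in pairs.

Our proof needs no degeneration, monomial combinatorics, or homological algebra.
It has two steps. A computation with traces gives, for every ideal
$I\subseteq S=\kk[x,y,z]$ of colength $d$,
$$\dim_\kk T(I)\leq d+2\dim_\kk\End_{\kk[y,z]}(S/I).$$
Next, $I$ contains a polynomial of degree at most $r$, which we may take to be monic in $x$.
Hence $S/I$ is generated by $r$ elements over $\kk[y,z]$, and the endomorphism ring has
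dimension at most $rd$.

The first step is an equality for $I=\mm^r$. Thus the factor $\frac43$ comes entirely from the
second step, and a little more care there recovers the bound of \cite{MR} in a few lines.
Moreover, the first step works in any number of variables, and leads to a proof of the whole
conjecture. To our knowledge, this result is new for $n\geq4$.

\begin{introB}
Let $n\geq2$ and $d\leq\binom{r+n-1}{n}$. Every $[I]\in\Hilb^d\Aff^n$ satisfies
$$\dim_\kk T(I)\leq\binom{r+n-1}{n-1}\binom{r+n-2}{n-1}=\dim_\kk T(\mm^r).$$
\end{introB}

The use of commuting matrices to study $\Hilb^d\Aff^n$ is well established, see
\cite{Nakajima,HenniJardim}. For $n=2$, our trace computation is the one in Nakajima's proof
of Fogarty's theorem \cite[Chapter 1]{Nakajima}. The point here is to apply it to two of the
variables when more are present. The results of \cite{RS} on signatures and on the second
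Brian\c{c}on-Iarrobino conjecture are neither used nor reproved.

\medskip

\noindent{\bf Organization.}
In Section \ref{SectionTangent} we bound $T(I)$ by centralizers, and in Section
\ref{SectionGlobal} we deduce Theorem \ref{TheoremFourThirds}. These two sections contain the
entire proof of the theorem of Ramkumar and Sammartano.
The remaining ones concern the sharp inequality: Section \ref{SectionThree} treats $n=3$, and
Section \ref{SectionAll} treats arbitrary $n$.

\section{The tangent space}\label{SectionTangent}

Throughout, $\kk$ is an infinite field of any characteristic, $n\geq2$, and $d,r$ are
positive integers. For an ideal $I\subseteq S$ of colength $d$ we set $A=S/I$, and we use the
standard identification $T(I)=\Hom_S(I,A)$ \cite[18.29]{MillerSturmfels}.
We denote multiplication by $x_i$, on $S$ or on $A$, simply by $x_i$.

\begin{definition}
For $0\leq b\leq n-2$, let $C_b$ be the space of $\kk$-linear endomorphisms of $A$ that
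commute with $x_{b+1},\ldots,x_n$, and let $c_b=\dim_\kk C_b$. Note that $c_0=d$.
\end{definition}

\begin{prop}\label{PropositionCentralizers}
For every $[I]\in\Hilb^d\Aff^n$ we have
$$\dim_\kk T(I)\leq(c_0+c_1+\cdots+c_{n-2})+c_{n-2}.$$
In particular, $\dim_\kk T(I)\leq d+2c_1$ when $n=3$.
\end{prop}

\begin{proof}
Let $W$ be the space of $\kk$-linear maps $\psi:S\to A$ whose restriction to $I$ is
$S$-linear. Restriction $W\to T(I)$ is surjective with kernel $E=\End_\kk(A)$, so
$\dim_\kk W=d^2+\dim_\kk T(I)$.
For $\psi\in W$, the commutator $\psi_i=\psi x_i-x_i\psi$ vanishes on $I$, so it is an element
of $E$. Since the variables commute,
\begin{equation}\label{EquationJacobi}
[\psi_i,x_j]=[\psi_j,x_i].
\end{equation}

Let $W_b=\{\psi\in W:\psi_{b+1}=\cdots=\psi_n=0\}$. Then $W_0=\Hom_S(S,A)$ has dimension $d$.
For $1\leq b\leq n-2$, the map $\psi\mapsto\psi_b$ embeds $W_b/W_{b-1}$ in $C_b$, by
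\eqref{EquationJacobi}. Hence $\dim_\kk W_{n-2}\leq c_0+\cdots+c_{n-2}$.

Again by \eqref{EquationJacobi}, the map $\psi\mapsto(\psi_{n-1},\psi_n)$ embeds $W/W_{n-2}$
in the kernel of
$$\delta:E\oplus E\to E,\qquad\delta(U,V)=[U,x_n]-[V,x_{n-1}].$$
For $G\in E$ we have
$\tr\big(G\,\delta(U,V)\big)=\tr\big(U[x_n,G]\big)-\tr\big(V[x_{n-1},G]\big)$.
Thus, under the nondegenerate trace form on $E$, the orthogonal of the image of $\delta$ is
$C_{n-2}$. It follows that $\delta$ has rank $d^2-c_{n-2}$, and its kernel has dimension
$d^2+c_{n-2}$. Adding the two estimates and canceling $d^2$ gives the result.
\end{proof}

About the fat point we only need a lower bound. Any $\kk$-linear map
$\mm^r/\mm^{r+1}\to\mm^{r-1}/\mm^r$ induces an $S$-linear map $\mm^r\to S/\mm^r$, so
\begin{equation}\label{EquationFatPoint}
\dim_\kk T(\mm^r)\geq\binom{r+n-1}{n-1}\binom{r+n-2}{n-1}.
\end{equation}

\section{Global estimates}\label{SectionGlobal}

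In this section $S=\kk[x,y,z]$, so that $C_1=\End_{\kk[y,z]}(A)$.

\begin{thm}\label{TheoremFourThirds}
If $d\leq\binom{r+2}{3}$, then every $[I]\in\Hilb^d\PP^3$ satisfies
$$\dim_\kk T(I)\leq(2r+1)d\leq\frac43\dim_\kk T(\mm^r).$$
\end{thm}

\begin{proof}
Choosing a plane that misses the subscheme, we may assume $[I]\in\Hilb^d\Aff^3$.
The polynomials of degree at most $r$ form a space of dimension $\binom{r+3}{3}>d$, so $I$
contains one that is nonzero. After a general linear change of coordinates and a rescaling, it
is monic in $x$. Hence $1,x,\ldots,x^{r-1}$ generate $A$ as a $\kk[y,z]$-module.
An element of $C_1$ is determined by its values on these generators, so $c_1\leq rd$.
Proposition \ref{PropositionCentralizers} and \eqref{EquationFatPoint} now give
$$\dim_\kk T(I)\leq(2r+1)d\leq(2r+2)\binom{r+2}{3}
=\frac43\binom{r+2}{2}\binom{r+1}{2}\leq\frac43\dim_\kk T(\mm^r).\qedhere$$
\end{proof}

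\begin{cor}
We have $\dim\Hilb^d\PP^3\leq3.64\cdot d^{4/3}$ for $d\gg0$.
\end{cor}

\begin{proof}
We may assume that $\kk$ is algebraically closed. The least $r$ with $d\leq\binom{r+2}{3}$
satisfies $(r-1)^3<6d$. So all tangent spaces have dimension at most
$2\sqrt[3]{6}\,d^{4/3}+3d$, and $2\sqrt[3]{6}<3.64$.
\end{proof}

\section{Extremality of the fat point in dimension three}\label{SectionThree}

To remove the factor $\frac43$ we need a better estimate for $c_1$, and for this we pass to
monomial ideals. A monomial ideal $I$ is {\bf strongly stable} if $mx_j\in I$ implies
$mx_i\in I$, for all monomials $m$ and all $i<j$. The following reduction is standard, and is
also the starting point of \cite{RS}.

\begin{lemma}\label{LemmaReduction}
For every $[I]\in\Hilb^d\Aff^n$ there is a strongly stable ideal $J\subseteq S$ of colength
$d$ with $\dim_\kk T(I)\leq\dim_\kk T(J)$.
\end{lemma}

\begin{proof}
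An initial ideal of $I$ is a flat limit of ideals obtained from $I$ by scaling the variables
\cite[15.8]{Eisenbud}. By semicontinuity, passing to an initial ideal does not decrease the
dimension of the tangent space. So we may assume that $I$ is generated by monomials $g_i$.

An element $\varphi\in T(I)$ is given by the coefficients of the $\varphi(g_i)$ in the monomial
basis of $A$. They are subject to the relations
$(g_{ij}/g_i)\varphi(g_i)=(g_{ij}/g_j)\varphi(g_j)$, where $g_{ij}=\mathrm{lcm}(g_i,g_j)$.
Each resulting equation says that two coefficients agree or that one vanishes.
Hence, for monomial ideals, the dimension of the tangent space does not depend on the field,
and we may assume $\mathrm{char}\,\kk=0$. In this case, by Galligo's theorem, the initial ideal
of a homogeneous ideal in general coordinates is strongly stable \cite[15.9]{Eisenbud}.
We take it as $J$.
\end{proof}

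Now let $S=\kk[x,y,z]$. The next two statements are due to Mackenzie and Rezaee
\cite[Theorem 1, Corollary 1]{MR}. Their two correction terms appear here as a single one,
which Proposition \ref{PropositionCentralizers} doubles.

\begin{thm}\label{TheoremMR}
Let $[I]\in\Hilb^d\Aff^3$ be strongly stable, and let $p$ be least with $x^p\in I$. Then
$$\dim_\kk T(I)\leq d+2\sum_{i=0}^{p-1}\left(d-\binom{i+2}{3}\right)
=(2p+1)d-2\binom{p+2}{4}.$$
\end{thm}

\begin{proof}
An element $\varphi\in C_1$ is determined by the values $\varphi(x^i)$ with $i<p$.
Fix $i$, and let $e\geq1$ be least with $x^iz^e\in I$. Then $\varphi(x^i)\in(I:z^e)/I$.
The monomial ideal $I:z^e$ contains no monomial $m$ of degree less than $i$: otherwise, strong
stability would give $x^{\deg m+1}z^{e-1}\in I$, and so $x^iz^{e-1}\in I$.
Therefore $(I:z^e)/I$ has dimension at most $d-\binom{i+2}{3}$.
Summing over $i$ bounds $c_1$, and we conclude by Proposition \ref{PropositionCentralizers}.
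\end{proof}

\begin{cor}
Conjecture \ref{ConjectureBI} holds for $n=3$.
\end{cor}

\begin{proof}
Let $d=\binom{r+2}{3}$. By Lemma \ref{LemmaReduction} we may assume that $I$ is strongly
stable. It contains a monomial of degree $r$, hence $x^r$, and so $p\leq r$.
Extending the sum in Theorem \ref{TheoremMR} to all $i<r$ only adds positive terms. Thus
$$\dim_\kk T(I)\leq(2r+1)\binom{r+2}{3}-2\binom{r+2}{4}=\binom{r+2}{2}\binom{r+1}{2}
\leq\dim_\kk T(\mm^r).\qedhere$$
\end{proof}

\section{Extremality of the fat point in any dimension}\label{SectionAll}

In this section we prove Theorem \ref{TheoremAllDimensions}. We bound all the $c_b$ in terms of
the slices of $I$ along $x_n$, and then compare $I$ with $\mm^r$ by convexity.

Set $N_0(s)=1$ and $N_a(s)=s(s+1)\cdots(s+a-1)/a!$ for $a\geq1$. For $a\geq1$, the polynomial
$N_a$ is an increasing bijection of $[0,\infty)$, with $N_a(1)=1$ and
\begin{equation}\label{EquationPascal}
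N_a(s)=N_{a-1}(s)+N_a(s-1).
\end{equation}

\begin{definition}
Let $J\subseteq\kk[x_1,\ldots,x_a]$, with $a\geq1$, be a monomial ideal of finite colength
$\ell(J)$. Its {\bf radius} is the real number $\rho(J)\geq0$ such that
$\ell(J)=N_a(\rho(J))$. For $0\leq b\leq a$ we write $J^{(b)}=J\cap\kk[x_1,\ldots,x_b]$,
regarded as an ideal in $b$ variables.
\end{definition}

Thus $(x_1,\ldots,x_a)^r$ has radius $r$, the unit ideal has radius $0$, and a proper ideal has
radius at least $1$. If $J$ is strongly stable, then so are $J^{(b)}$ and $J:x_a$.

The next lemma is an analogue of Lov\'asz's form of the Kruskal-Katona theorem, and the
induction is modeled on Frankl's proof of that theorem \cite{Frankl}.
Estimates of this kind also occur in the study of extremal numbers of generators and syzygies,
cf.\ \cite{ERV,CavigliaMurai}.

\begin{lemma}\label{LemmaRadius}
Let $J\subseteq\kk[x_1,\ldots,x_a]$ be a proper strongly stable ideal of finite colength, and
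let $s=\rho(J)$. Then $\rho(J:x_a)\geq s-1$, and $\ell(J^{(b)})\leq N_b(s)$ for all
$0\leq b<a$.
\end{lemma}

\begin{proof}
Write $\bar J=J^{(a-1)}$ and $K=J:x_a$. Sorting the monomials outside $J$ according to
divisibility by $x_a$ gives $\ell(J)=\ell(\bar J)+\ell(K)$. By \eqref{EquationPascal}, the
first assertion is therefore equivalent to
\begin{equation}\label{EquationRestriction}
\ell(\bar J)\leq N_{a-1}(s),
\end{equation}
and the second follows by iterating \eqref{EquationRestriction}.

We prove \eqref{EquationRestriction} by induction on $a$ and, for fixed $a$, on $\ell(J)$.
If $a=1$, both sides equal $1$. Let $a\geq2$ and $\sigma=\rho(\bar J)\geq1$; we must show that
$\sigma\leq s$. Strong stability gives $K^{(a-1)}\subseteq\bar J:x_{a-1}$, so
$$\rho(K)\geq\rho\big(K^{(a-1)}\big)\geq\rho(\bar J:x_{a-1})\geq\sigma-1.$$
Here the first inequality is trivial if $K$ is the unit ideal, and otherwise holds by induction
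since $\ell(K)<\ell(J)$. The last one holds by induction on $a$. We obtain
$$N_a(s)=\ell(\bar J)+\ell(K)\geq N_{a-1}(\sigma)+N_a(\sigma-1)=N_a(\sigma).\qedhere$$
\end{proof}

From now on we set $a=n-1$, $z=x_n$, $N=N_a$, and
$$P=(N_0+N_1+\cdots+N_{a-1})+N_{a-1}.$$
The polynomial $P$ has nonnegative coefficients, and \eqref{EquationPascal} gives
\begin{equation}\label{EquationP}
P(s)=N_{a-1}(s+1)+N_{a-1}(s)=N(s+1)-N(s-1).
\end{equation}

\begin{prop}\label{PropositionSlices}
Let $[I]\in\Hilb^d\Aff^n$ be strongly stable. Write $I=\bigoplus_{t\geq0}J_tz^t$ with
$J_t\subseteq\kk[x_1,\ldots,x_a]$, and let $s_t=\rho(J_t)$. Then
$s_t\geq s_{t+1}\geq s_t-1$ for all $t$, and
$$\dim_\kk T(I)\leq\sum_{t\geq0}N(s_t)P(s_t).$$
\end{prop}

\begin{proof}
The ideals $J_t$ are strongly stable and satisfy $J_t\subseteq J_{t+1}\subseteq J_t:x_a$.
The first assertion follows from Lemma \ref{LemmaRadius}, or is trivial if $J_t$ is the unit
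ideal.

Fix $0\leq b\leq n-2$. An element $\varphi\in C_b$ is determined by its values on the monomials
$u\notin I$ in the variables $x_1,\ldots,x_b$. Given such a $u$, let $e$ be least with
$uz^e\in I$. Then $\varphi(u)$ lies in the kernel of $z^e:A\to A$. This kernel has the same
dimension as the cokernel, namely $\sum_{t<e}\ell(J_t)$. Since $t<e$ if and only if
$u\notin J_t$, summing over $u$ and using Lemma \ref{LemmaRadius} we get
$$c_b\leq\sum_{t\geq0}\ell(J_t)\,\ell\big(J_t^{(b)}\big)\leq\sum_{t\geq0}N(s_t)N_b(s_t).$$
It remains to substitute these bounds in Proposition \ref{PropositionCentralizers}.
\end{proof}

The final step is the usual argument for Karamata's inequality.

\begin{thm}\label{TheoremAllDimensions}
Let $n\geq2$ and $d\leq\binom{r+n-1}{n}$. Every $[I]\in\Hilb^d\Aff^n$ satisfies
$$\dim_\kk T(I)\leq\binom{r+n-1}{n-1}\binom{r+n-2}{n-1}=\dim_\kk T(\mm^r).$$
\end{thm}

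\begin{proof}
By Lemma \ref{LemmaReduction} we may assume that $I$ is strongly stable, and we use the
notation of Proposition \ref{PropositionSlices}.
Define $\Phi$ on $[0,\infty)$ by $\Phi(N(s))=N(s)P(s)$. Since $N'>0$ on $[0,\infty)$, the
function $\Phi$ is differentiable, with
$$\Phi'(N(s))=P(s)+P'(s)\,\frac{N(s)}{N'(s)}.$$
The functions $P$, $P'$, and $N/N'=\big(\sum_{i=0}^{a-1}\frac1{s+i}\big)^{-1}$ are nonnegative
and nondecreasing. Hence so is $\Phi'$, and $\Phi$ is convex.

Let $h_t=N(s_t)$ and $h_t^*=N\big(\max(r-t,0)\big)$ be the colengths of the slices of $I$ and
of $\mm^r$, respectively. By hypothesis, $\sum_th_t\leq\sum_th_t^*$.
Let $\tau\geq0$ be least with $s_\tau\geq r-\tau$. The inequalities
$s_t\geq s_{t+1}\geq s_t-1$ show that
$$h_\tau\leq h_t\leq h_t^*\quad\text{for }t<\tau,
\qquad\qquad h_t^*\leq h_t\leq h_\tau\quad\text{for }t\geq\tau.$$
In both cases, convexity gives
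$$\Phi(h_t)-\Phi(h_t^*)\leq\Phi'(h_t)(h_t-h_t^*)\leq\Phi'(h_\tau)(h_t-h_t^*).$$
The sum over $t$ of the right-hand sides is at most $0$. By Proposition
\ref{PropositionSlices} and \eqref{EquationP}, we conclude that
$$\dim_\kk T(I)\leq\sum_{t\geq0}\Phi(h_t)\leq\sum_{t\geq0}\Phi(h_t^*)
=\sum_{j=1}^rN(j)\big(N(j+1)-N(j-1)\big)=N(r+1)N(r).$$
This is the product of binomial coefficients in the statement. Taking $I=\mm^r$ and comparing
with \eqref{EquationFatPoint} shows that it equals $\dim_\kk T(\mm^r)$.
\end{proof}

\end{document}
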